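\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bK}{\mathbf K}
\newcommand{\bG}{\mathbf G}
\newcommand{\be}{\mathbf e}
\newcommand{\bh}{\mathbf h}
\newcommand{\bmm}{\mathbf m}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\br}{\mathbf r}
\newcommand{\bs}{\mathbf s}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\dT}{\,d\|T\|}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
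\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sing}{sing}

\title[Area-minimizing currents with real-analytic boundary]{Boundary singularities of area-minimizing currents with real-analytic boundary: planar frequency, unique continuation, and the optimal dimension bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $T$ be an area-minimizing integral current of dimension $n\ge3$ and arbitrary codimension in Euclidean space, whose boundary is a real-analytic submanifold $\Gamma$ with multiplicity one. We prove that the boundary singular set of $T$ has Hausdorff dimension at most $n-2$. This extends Almgren's interior theorem up to the boundary. The bound is optimal, and it fails for $C^\infty$ boundaries.

The main step is a strong unique continuation theorem: a boundary point at which $T$ is approximated to every order by minimal submanifolds containing $\Gamma$ is regular. To prove it we adapt the planar frequency of Krummel and Wickramasekera to nearly minimal graphs containing $\Gamma$. Its monotonicity improves infinite order contact to contact at the rate $e^{-c/r}$. A Phragm\'en--Lindel\"of argument on each side of $\Gamma$ then shows that at this rate the sheets of $T$ coincide.
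\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Historical context and the main result}
Let $T$ be an $n$-dimensional locally area-minimizing integral current in an open set $U\subset\R^{n+m}$. Suppose that $\partial T=\cur\Gamma$ in $U$, where $\Gamma$ is an oriented, properly embedded smooth submanifold of dimension $n-1$. Away from $\Gamma$, the singular set of $T$ has Hausdorff dimension at most $n-2$ by Almgren's theorem (\cite{Alm}; see also \cite{DS14}, \cite{DS16}). Along $\Gamma$ much less is known. Following \cite{DDHM}, call $Z\in\Gamma$ \emph{regular} if, near $Z$, the support of $T$ is contained in a smooth embedded $n$-dimensional submanifold. The remaining points of $\Gamma$ form the \emph{boundary singular set} $\sing_bT$.

Allard (\cite{All75}) proved that boundary points of density $1/2$ are regular. Hardt and Simon (\cite{HS}) proved that $\sing_bT$ is empty if $m=1$. If $m\ge2$, other sheets of $T$ may pass through a boundary point, and singularities occur. De~Lellis, De~Philippis, Hirsch and Massaccesi (\cite{DDHM}) proved that $\sing_bT$ is nowhere dense in $\Gamma$. Their theorem does not bound its measure or its dimension, and they gave a $C^\infty$ boundary in $\R^4$ for which $\sing_bT$ has the same dimension as $\Gamma$.

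Such examples rely on contact of infinite order. Since the work of White on surfaces (\cite{Whi}), real-analyticity of $\Gamma$ has been the natural hypothesis under which to expect a better theory. To our knowledge, for $n\ge3$ it was not known under this hypothesis even that $\mathcal H^{n-1}(\sing_bT)=0$. We prove the optimal bound.

\begin{theorem}\label{main}
Let $n\ge3$ and $m\ge1$, and let $T$ and $\Gamma$ be as above. If $\Gamma$ is real-analytic, then
\[
\dim_{\mathcal H}(\sing_bT)\le n-2 .
\]
\end{theorem}

Thus the whole singular set of $T$, interior and boundary, has codimension at least two. The bound is attained by the product of $\R^{n-2}$ with the calibrated current $\cur{\{w=0,\ \operatorname{Im}z>0\}}+\cur{\{z=0\}}$ in $\mathbb C^2$. The product of $\R^{n-2}$ with the example of \cite{DDHM} shows that ``real-analytic'' cannot be replaced by ``smooth''. We do not address rectifiability of $\sing_bT$, boundaries of higher multiplicity, or curved ambient spaces. From now on $n\ge3$ and $\Gamma$ is real-analytic.

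\subsection{Order of contact and a decomposition of the boundary}

\begin{definition}\label{order}
Let $Z\in\Gamma$. A \emph{model at $(Z,r)$} is a minimal submanifold $M\supset\Gamma\cap\bB_r(Z)$ which, after a rigid motion taking $Z$ to $0$, is the graph of a function $u:B_{2r}\subset\R^n\to\R^m$ that extends holomorphically to $\{x\in\mathbb C^n:|x|<2r\}$ with $|Du|\le1/10$. Set
\[
\bh(Z,r)=\inf_M\ \sup_{X\in\spt T\cap\bB_r(Z)}\dist(X,M),
\]
where $M$ ranges over the models at $(Z,r)$. We say that $Z$ has \emph{infinite order} if $\bh(Z,r)=O(r^j)$ as $r\to0$ for every $j$, and \emph{finite order} otherwise.
\end{definition}

Models exist for small $r$ by the Cauchy--Kovalevskaya theorem, and $\bh(Z,r)$ is nondecreasing in $r$. Theorem~\ref{main} is the conjunction of the next two results.

\begin{theorem}[unique continuation]\label{ucp}
Every point of infinite order is regular.
\end{theorem}

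\begin{theorem}\label{finite}
The singular points of finite order form a set of Hausdorff dimension at most $n-2$.
\end{theorem}

In Theorem~\ref{ucp} the approximating submanifold may change with the scale, and this is the main difficulty. The hypothesis yields only a formal power series solution of the minimal surface system, with no evident reason to converge.

\subsection{Planar frequency at the boundary: outline of the proof}
Krummel and Wickramasekera (\cite{KW1}) introduced a frequency function for an area-minimizing current relative to a plane. It is built from integrals over the current itself. Subtracting from the first variation an identity satisfied by the projection of the current leaves errors of higher order in the tilt, and these are controlled by assuming that the current already decays to the plane. This suits the boundary problem well, because the reference surface need not follow the average of the sheets, which in general does not contain $\Gamma$. We replace the plane by nearly minimal graphs containing $\Gamma$ and prove Theorem~\ref{ucp} in two steps.

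\begin{itemize}
\item[(a)] Suppose that such a graph has contact of order $k$ with $T$. On the ball of radius $c/k$, frequency monotonicity bounds the next term of the formal series by the distance from $T$ to the graph, with a constant close to $1$. Adding this term multiplies the distance by little more than $2$. Shrinking the radius to $c/(k+1)$ divides it by nearly $e$. Since $2<e$, the distances decay geometrically, and the sheets of $T$ are within $e^{-c_0/r}$ of one another at distance $r$ from the point (Section~\ref{sec:exp}).
\item[(b)] A bounded holomorphic function on a disk which decays at this rate at a boundary point vanishes identically, by the uniqueness theorem of Watson (\cite{Wat}). We prove the analogue for the separation between the sheets of $T$, over a ball touching $\Gamma$ from one side (Section~\ref{sec:watson}).
\end{itemize}
The two rates match exactly. For this reason step (a) needs constants that are nearly sharp, and a solution operator for the Laplacian with the right dependence on the degree (Lemma~\ref{poly}). Theorem~\ref{finite} follows from blow-ups relative to models and a covering argument (Section~\ref{sec:finite}).

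\section{Earlier work: a comparison}

The closest general result is the density theorem of \cite{DDHM}. It is proved by studying \emph{collapsed} points, near which the boundary density is constant. The points that matter here are not of this kind. From \cite{DDHM} we take the basic theory of boundary tangent cones, the $(Q-\frac12)$-valued maps, and the idea of using, in a frequency function, a distance whose gradient is tangent to $\Gamma$. For boundaries of higher multiplicity, one-sided points and the density of the regular set are treated in \cite{DNS}, \cite{NR}, \cite{Fle} and \cite{FR}.

White (\cite{Whi}) excluded boundary branch points for least area disks with analytic boundary, and asked whether two-dimensional minimizing currents with analytic boundary have finite topology. That question is not our subject. De~Lellis and Zhao (\cite{DZ}) settled its linearized form. We use their boundary H\"older estimate, which holds in all dimensions, and their device of subtracting an odd harmonic function.

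In the interior, Brena and Decio (\cite{BD}) proved unique continuation for a minimizing current having infinite order contact with one fixed minimal submanifold. Approximating by the best minimal submanifold at each scale is the idea of Brena, De~Lellis and Franceschini (\cite{BDF}). The graphs glued together in Section~\ref{sec:watson} are a simple form of Almgren's center manifold. Planar frequency has been developed further, for interior singularities, in \cite{KW3}, \cite{KW4}, \cite{KMW} and \cite{MS}. We also use the arguments of Gehring (\cite{Geh}), Weiss's form of frequency monotonicity (\cite{Wei}), and H\"ormander's pseudoconvexity condition for Carleman estimates (\cite[Chapter~28]{Hor}).

\section{Preliminaries}

\subsection{General notation}
We write $X=(x,y)\in\R^n\times\R^m$, $\pi(X)=x$, $x=(x',x_n)$ and $\bar x=(x',-x_n)$. Open balls in $\R^n$ and $\R^{n+m}$ are $B_r(x)$ and $\bB_r(X)$, and $\bC_r(x)=B_r(x)\times\R^m$. Centers at the origin are omitted. The plane $P_0=\R^n\times\{0\}$ has orientation $\vec e$, and $P_0^\pm=P_0\cap\{\pm x_n>0\}$. We set
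\[
\bK_Q=Q\cur{P_0^+}+(Q-1)\cur{P_0^-}.
\]
The image of $T$ under $X\mapsto(X-Z)/r$ is $T_{Z,r}$. Constants $C$ depend only on $n,m,Q$ unless otherwise indicated.

\subsection{Boundary points and tangent cones}
We use the following facts (\cite{All75}, \cite[Chapter~3]{DDHM}).
\begin{itemize}
\item[(B1)] For $Z\in\Gamma$ let $\Theta(Z,r)=\|T\|(\bB_r(Z))/|B_r|$. Then $e^{Ar}\Theta(Z,r)$ is nondecreasing, where $A$ is a multiple of the curvature of $\Gamma$, and the density $\Theta(Z)=\Theta(Z,0^+)$ is at least $1/2$. Minimizers with locally bounded masses and smoothly converging boundaries subconverge to a minimizer. Masses and supports converge, and boundary densities are upper semicontinuous. A minimizer with linear boundary and constant $\Theta(0,\cdot)$ is a cone.
\item[(B2)] For a minimizing cone with linear boundary, the boundary points of density at least that of the vertex form a subspace, the \emph{spine}. If the spine has dimension $n-1$, or if the cone lies in an $n$-plane, then the cone is \emph{flat}, that is, an orthogonal image of some $\bK_Q$. The points of $\Gamma$ with no flat tangent cone form a set of dimension at most $n-2$.
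\item[(B3)] Points of density $1/2$ are regular.
\end{itemize}

Fix $Q\ge2$ and a small $\delta=\delta(n,m,Q)>0$. We say that $T$ satisfies \emph{hypothesis} (H) in $\bC_R$ if:
\begin{itemize}
\item $T$ is minimizing in $\bC_R$ and has bounded support, and $\partial T=\cur\Gamma$ there;
\item $\pi$ maps $\Gamma$ diffeomorphically onto $\{x\in B_R:x_n=\psi(x')\}$, where $|D\psi|\le\delta$;
\item $\pi_\#T$ has multiplicity $\bq=Q$ where $x_n>\psi(x')$, and $\bq=Q-1$ where $x_n<\psi(x')$;
\item $\|T\|(\bB_r(X))\le Cr^n$ for all balls in $\bC_R$.
\end{itemize}
By (B1), interior monotonicity and the constancy theorem, (H) holds for $T\llcorner\bB_{2R}$ whenever $T$ is close enough to $\bK_Q$ in a large ball and $\Gamma$ is smoothly close to $\partial P_0^+$. Under (H) every fibre of $\pi$ over $B_R$ meets $\spt T$. We write $z=(x',x_n-\psi(x'))$.

\subsection{Minimal graphs}
Let $J(p)=\sqrt{\det(I+p^Tp)}$ and $\cM u=\dv DJ(Du)$. The following facts are standard.
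\begin{itemize}
\item[(M1)] If $\|Du\|_{C^1(B_1)}$ is small, there is $w$ with $\cM w=0$ and $\|w-u\|_{C^1(B_1)}\le C\sup|\cM u|$. (Solve the Dirichlet problem by contraction in $C^{1,1/2}$.)
\item[(M2)] Solutions $w,w'$ of $\cM w=0$ in $B_1$ with small gradients satisfy $\|Dw\|_{C^j(B_{1/2})}\le C_j\sup|Dw|$ and $\|w-w'\|_{C^j(B_{1/2})}\le C_j\|w-w'\|_{L^1(B_1)}$.
\item[(M3)] There is $\theta_0=\theta_0(n,m)\in(0,1/8)$ with the following property. Suppose that $\psi$ and Cauchy data $(w,\partial_nw)$ on $\{x_n=\psi(x')\}$ are holomorphic and small on $\{x'\in\mathbb C^{n-1}:|x'|<1/8\}$. Then $\cM w=0$ has a unique holomorphic solution with these data on $\{x\in\mathbb C^n:|x|<\theta_0\}$. It tends to zero with $\psi$ and the data, and it depends holomorphically on parameters.
\end{itemize}

\subsection{Dirichlet energy minimizing multi-valued functions}\label{sec:multi}
We identify $\mathcal A_Q(\R^m)$ with a cone in some $\R^N$, by a bi-Lipschitz embedding that preserves Dirichlet energy (\cite[Corollary~2.2]{DS11}). A map $f\in W^{1,2}(B_R;\mathcal A_Q(\R^m))$ is \emph{admissible} if $0$ is one of the values of $f(x)$ for a.e.\ $x$ with $x_n<0$. Its \emph{sheets} $f_i$ are its $Q$ values where $x_n>0$, and the $Q-1$ values left after deleting one zero where $x_n<0$. These are the $(Q-\frac12)$-valued maps with zero interface of \cite{DDHM}. For Lipschitz admissible $f$ we put $\bG_f=\operatorname{graph}f-\cur{P_0^-}$.

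A \emph{minimizer} is an admissible map of least energy among admissible compactly supported perturbations. Sequences of minimizers bounded in $W^{1,2}$ subconverge to minimizers, with local convergence of energy (\cite[Chapter~4]{DDHM}). By \cite[Theorem~3.1]{DZ} and the Caccioppoli inequality, there is $\alpha=\alpha(n,Q)\in(0,1)$ such that a minimizer on $B_2$ satisfies
\begin{equation}\label{holder}
[f]_{C^{0,\alpha}(B_{1/4})}\le C\|Df\|_{L^2(B_1)}\le C\sup_{B_2}|f| .
\end{equation}

By the Lipschitz extension theorem (\cite[Theorem~1.7]{DS11}) there are Lipschitz retractions $\mathsf p^+$ of $\R^N$ onto $\mathcal A_Q(\R^m)$, and $\mathsf p^-$ of $\R^N$ onto the set of tuples containing $0$. For $G:B_R\to\R^N$ define
\[
\cR G(x)=\begin{cases}\mathsf p^-(G(x))&\text{if }x_n\le0,\\
\mathsf p^+\big(G(x)+\mathsf p^-(G(\bar x))-G(\bar x)\big)&\text{if }x_n\ge0.\end{cases}
\]
The two formulas agree when $x_n=0$. So $\cR G$ is admissible if $G\in W^{1,2}$, and $|D\cR G|(x)\le C|DG|(x)+C|DG|(\bar x)$. If the values of $G$ at both $x$ and $\bar x$ are permitted for an admissible map, then $\cR G=G$ at both points. Applying $\cR$ to the usual Lipschitz truncations shows that Lipschitz admissible maps are dense, in $W^{1,2}$, among admissible maps.

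\section{Local estimates and blow-ups relative to a graph}\label{sec:local}

Assume (H). A \emph{reference graph} on an open set $\Omega\subset B_R$ is a smooth $u:\Omega\to\R^m$ with
\[
|Du|\le\delta,\qquad|D^2u|+|D^3u|\le1,\qquad\Gamma\cap\pi^{-1}(\Omega)\subset M:=\operatorname{graph}u .
\]
Put $\bmm=|\cM u|+|D\cM u|$. Up to a constant, $\bmm$ bounds the mean curvature $\vec H$ of $M$ and its derivative. Near $M$ let $\bp$ be the nearest point projection, and let $\bn(X)=X-\bp(X)$. Let $\Pi$ and $\Pi^\perp$ be the projections onto the tangent and normal spaces of $M$ at $\bp(X)$. Let $\Pi_T$ be the projection onto the approximate tangent plane of $T$ at $X$. Define
\[
\be=|\vec T-\vec M\circ\bp|,\qquad L=\Pi^\perp\Pi_T\Pi .
\]
If $A=A_{\bn}$ is the Weingarten map of $M$ in the direction $\bn$, then
\begin{equation}\label{Dp}
D\bp=(I-A)^{-1}\Pi,\qquad D\bn=\Pi^\perp-A(I-A)^{-1}\Pi,\qquad\tr A=\vec H\cdot\bn .
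\end{equation}

\begin{proposition}\label{local}
There is $\gamma=\gamma(n,m,Q)\in(0,1/2]$ with the following property. Let $u$ be a reference graph on $B_{2\ell}(x_0)$, $\ell\le1$, and suppose that
\[
h:=\sup_{\spt T\cap\bC_{2\ell}(x_0)}|y-u(x)|+\ell^2\sup\bmm\le\delta\ell .
\]
Then
\begin{gather}
\ell^{-n}\int_{\bC_\ell(x_0)}\be^{2+\gamma}\dT\le C(h/\ell)^{2+\gamma},\label{higher}\\
\sup_{\spt T\cap\bC_\ell(x_0)}|y-u|^2\le C\ell^{-n}\int_{\bC_{2\ell}(x_0)}|y-u|^2\dT+C\ell^4\sup\bmm^2.\label{meanvalue}
\end{gather}
\end{proposition}

The curvature of $M$ does not appear on the right-hand sides, although it may be far larger than $h$.

\begin{proof}
Rescale so that $\ell=1$, and let $\bmm_0=\sup\bmm$. The quantities $|\bn|$ and $|y-u|$ are comparable. By \eqref{Dp}, the function $w=|\bn|^2$ satisfies $\dv_TDw\ge-C(w+\bmm_0^2)$. Fields of the form $w\,D\zeta-\zeta\,Dw$ vanish on $\Gamma$, so they may be used in the first variation formula. The usual monotonicity computation (\cite[\S17]{Sim}) then gives
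\[
\frac d{dr}\Big(r^{-n}\int_{\bB_r(X)}w\dT\Big)\ge-Cr^{1-n}\int_{\bB_r(X)}(w+\bmm_0^2)\dT .
\]
Since the density is at least $1$ on $\spt T\setminus\Gamma$, this proves \eqref{meanvalue}. We prove \eqref{higher} in four steps.

\emph{Step 1: straightening.} Use coordinates $z$ and $\eta=y-u(x)$, and let $T'$ be the image of $T$. Its boundary is $\partial\cur{P_0^+}$. For a current $S$ with the same projection as $T'$, put
\[
\mu_S(E)=\int_{\pi^{-1}E}|\vec S-\vec e\,|^2\,d\|S\|=2\|S\|(\pi^{-1}E)-2\int_E\bq .
\]
Write $\mu=\mu_{T'}$, $\be'=|\vec T'-\vec e\,|$ and $\nu(E)=\int_{\pi^{-1}E}\be'\,d\|T'\|$. We claim that if $B$ is a closed ball and $S-T'$ is a compactly supported integral cycle in $B\times\R^m$, then
\begin{equation}\label{quasi}
\mu(B)\le(1+C\delta)\mu_S(B)+C\delta^{-1}\bmm_0^2|B| .
\end{equation}
In the new coordinates area is $\int F(z,\vec S)\,d\|S\|$, where $F(z,\cdot)$ is a Euclidean norm on $n$-vectors within $C\delta$ of the standard one. Let $\omega$ be the $n$-form given by the differential of $F(z,\cdot)$ at $\vec e$. For unit $\vec s$,
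\[
F(z,\vec s)-\langle\omega,\vec s\rangle=(\tfrac12+O(\delta))\,|\vec s-\vec e\,|^2 .
\]
For simple $\vec s$ this remains true if we delete the terms of $\omega$ containing two or more $d\eta_a$, since their coefficients are $O(\delta)$. What is left is $F(z,\vec e)\,dz+\sum_ad\eta_a\wedge(P^a\lrcorner\,dz)$, with $\dv P^a=(\cM u)^a$. Subtract from $P^a(z)$ a field of size at most $C\bmm_0$ having the same divergence. The form is now closed, at the cost of an error $O(\bmm_0|\vec s-\vec e\,|)$ in the last identity. Minimality of $T$ and Young's inequality give \eqref{quasi}.

We have $\be\le C(\be'+h)$. By scaling and covering, it therefore suffices to bound $\int_{\bC_1}\be'^{\,2+\gamma}\,d\|T'\|$ when \eqref{quasi} holds in $\bC_4$ and $|\eta|+\bmm_0\le h$ there. In the rest of the proof the center of the balls is arbitrary unless specified.

\emph{Step 2: $\mu(B_3)\le Ch^2$.} Let $3\le s<t\le7/2$. Choose $\chi$ with $\chi=0$ on $B_s$, $\chi=1$ near the complement of $B_t$, and $|D\chi|\le2/(t-s)$. Let $S$ be the image of $T'$ under $(z,\eta)\mapsto(z,\chi\eta)$. Then $\mu_S(B_s)=0$. If $t-s\ge h$, this map preserves the $\vec e$ component of $\vec T'$ and makes the other components $O(\be'+h/(t-s))$. So \eqref{quasi} gives
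\[
\mu(B_s)\le C\mu(B_t\setminus B_s)+Ch^2(t-s)^{-2}.
\]
If $t-s<h$ this holds by the mass bound. Hole filling and the standard iteration prove the claim.

\emph{Step 3: graphical competitors.} Consider a ball, rescaled to $B_4$, that is centered on $\{z_n=0\}$. Suppose that $\mu(B_4)\le E$ with $E$ small, and let $\beta=1/(4n)$. The current $T'+\cur{P_0^-}$ has no boundary and projects with multiplicity $Q$. The Lipschitz approximation of \cite[Proposition~3.2]{DS14}, which does not require minimality, gives a $Q$-valued map on $B_3$ with Lipschitz constant $CE^\beta$. Its graph agrees with this current over the complement of a set of measure $CE^{1-2\beta}$. Discard also the set, of measure at most $CE$, over which $T'$ has a negatively oriented point. Make the remaining set $K$ symmetric under $z\mapsto\bar z$, and apply $\cR$. We obtain an admissible $f$ with
\begin{equation}\label{lip}
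\Lip f\le CE^\beta,\quad T'=\bG_f\text{ over }K,\quad|B_3\setminus K|\le CE^{1-2\beta},\quad\int_{B_3}|Df|^2\le CE .
\end{equation}

Let $G:B_3\to\R^N$ satisfy $\Lip G+\sup|G-f|\le CE^\beta$, let $0<s<t\le3$, and let $j\in\mathbb N$. We claim that, for $E$ small depending on $j,s,t,\delta$,
\begin{multline}\label{compare}
\mu(B_s)\le(1+C\delta)\int_{B_t}|D\cR G|^2+\frac Cj\Big(E+\int_{B_3}|DG|^2\Big)\\
+C'\int_{B_t\setminus B_s}|G-f|^2+C'E^{\frac{2n-1}{2n-2}}+C\delta^{-1}\bmm_0^2,
\end{multline}
where $C'$ depends also on $j,s,t$. Divide $B_t\setminus B_s$ into $j$ annuli of equal width, and pick the one on which $\int(|Df|^2+|DG|^2)$ is least. Let $\chi$ be a radial function passing from $0$ to $1$ across its inner half, and let $g=\cR(\chi f+(1-\chi)G)$. Then $\Lip g\le C'E^\beta$. In the outer half there is a sphere over which the slice of $T'-\bG_f$ is a cycle of mass at most $C'E^{1-2\beta}$. Replace $T'$ inside this sphere by $\bG_g$ plus an isoperimetric filling of the slice. Now \eqref{quasi} and the Taylor expansion of area give \eqref{compare}.

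For a ball that misses $\{z_n=0\}$ the same argument applies, with no half-plane added and with an ordinary retraction in place of $\cR$.

\emph{Step 4: higher integrability.} Let $G$ be the mean of $f$, so that $\cR G$ is constant. By \eqref{lip}, $\int|Df|\le C\nu(B_4)+CE^{1-\beta}$. Also $\|f-G\|_{L^2}\le\epsilon\|Df\|_{L^2}+C_\epsilon\|Df\|_{L^1}$ for every $\epsilon>0$. Insert these in \eqref{compare}, moving the center to $\{z_n=0\}$ if necessary. For every $\epsilon>0$, and every ball for which $r^{-n}\mu(B_{24r})$ is small depending on $\epsilon$, we get
\begin{equation}\label{reverse}
\mu(B_r)\le\epsilon\mu(B_{24r})+C_\epsilon r^{-n}\nu(B_{24r})^2+Ch^2r^n .
\end{equation}

Put $F(\lambda,s)=\int_{\bC_s\cap\{\be'>\lambda\}}\be'^{\,2}\,d\|T'\|$. Let $s\le2$ and $C_1h\le\lambda\le1/C_1$, with $C_1$ large. At almost every point of $\bC_s\cap\{\be'>\lambda\}$, small balls $B_r$ about its projection satisfy $\mu(B_r)\ge\lambda^2|B_r|$. Take the largest dyadic $r\le1$ with this property. By Step~2, $r\le C(h/\lambda)^{2/n}$. Since $\mu(B_{128r})\le C\lambda^2r^n$, \eqref{reverse} gives $\nu(B_{24r})\ge\lambda r^n/C$. The mass over $B_{24r}$ is at most $Cr^n$. So for a small constant $a$, at least half of $\nu(B_{24r})$ comes from $\{\be'>a\lambda\}$. Let $s'=s+C(h/\lambda)^{2/n}$. The Vitali lemma gives, for any $b>1$,
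\begin{align*}
F(b\lambda,s)\le F(\lambda,s)&\le C\lambda\int_{\bC_{s'}\cap\{\be'>a\lambda\}}\be'\,d\|T'\|\\
&\le\frac CbF(b\lambda,s')+\frac Ca\big(F(a\lambda,s')-F(b\lambda,s')\big).
\end{align*}
Taking $b=2C$ yields $F(b\lambda,s)\le\vartheta F(a\lambda,s')$ with a constant $\vartheta<1$. Iterate along a geometric sequence of levels. The radii increase by less than $1$ in total if $C_1$ is large. Hence $F(\lambda,1)\le Ch^2(h/\lambda)^{2\gamma}$ for some $\gamma>0$ and all $\lambda\in[h,2]$. Since $\be'\le2$, integration in $\lambda$ proves \eqref{higher}.
\end{proof}

\begin{proposition}\label{blowup}
Let $T_k$ satisfy {\rm(H)} in $\bC_{2R}$, with $\psi_k\to0$ in $C^1$. Let $u_k\to0$ in $C^3$ be reference graphs on $B_{2R}$ with $\cM u_k=0$. Suppose that $h_k\to0$ and that $(y-u_k)/h_k$ is uniformly bounded on $\spt T_k$. Then there is a minimizer $f$ on $B_R$ such that, along a subsequence,
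\[
\int\zeta\Big(x,\frac{y-u_k(x)}{h_k}\Big)\,d\|T_k\|\to\int\sum_i\zeta(x,f_i(x))\,dx\qquad\text{for all }\zeta\in C_c(\bC_R).
\]
\end{proposition}

\begin{proof}
Scale so that $R=3$. By Proposition~\ref{local} and a covering, Step~3 applies with $E$ a fixed multiple of $h_k^2$. Let $f_k$ and $K_k$ be as in \eqref{lip}. After truncation, $f_k/h_k$ is bounded. A subsequence converges to an admissible $f$, weakly in $W^{1,2}$ and strongly in $L^2$, and the stated convergence follows from \eqref{lip}. Since $|B_3\setminus K_k|\to0$,
\[
\int_{B_s}|Df|^2\le\liminf_kh_k^{-2}\int_{B_s\cap K_k}|Df_k|^2\le\liminf_kh_k^{-2}\mu_k(B_s).
\]
Let $g$ be admissible and equal to $f$ outside $B_s$, $s<3$. Let $\tilde g$ be a Lipschitz admissible approximation of $g$, and apply \eqref{compare} with $G=h_k\tilde g$. Here $\bmm_0=0$, and $\delta$ may be taken arbitrarily small for large $k$. Let $k\to\infty$, $\tilde g\to g$, $j\to\infty$ and $t\to s$, in this order. We obtain $\int_{B_s}|Df|^2\le\int_{B_s}|Dg|^2$.
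\end{proof}

\section{The frequency function relative to a graph and its approximate monotonicity}\label{sec:freq}

\subsection{Variational formulas}
Let $u$ be a reference graph, with $|y-u|$ small on $\spt T$ over the region considered. Functions on $M$ are extended by composition with $\bp$. Integrals in this section are taken with respect to $\|T\|$. We write $|W|_1=|W|+|\nabla W|$ and
\[
\br=(\be+|\bn|)^3+\bmm|\bn| .
\]

\begin{lemma}\label{variations}
Let $\chi$ be a function and $W$ a tangent vector field on $M$, both $C^1$ with compact support. Then
\begin{gather}
\Big|\int|\bn|^2\dv W+2\bn\cdot LW\Big|\le C\int|W|_1\br,\label{v1}\\
\Big|\int\chi|L|^2+\bn\cdot L\nabla\chi\Big|\le C\int|\chi||\bn|^2+|\chi|_1\br .\label{v2}
\end{gather}
If $W$ is tangent to $\Gamma$ along $\Gamma$, then also
\begin{equation}\label{v3}
\Big|\int\langle\nabla W,L^*L\rangle-\tfrac12|L|^2\dv W\Big|\le C\int|W||\bn||L|+|W|_1(|\bn|^2+\br).
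\end{equation}
\end{lemma}

\begin{proof}
The first variation of $T$ vanishes on fields tangent to $\Gamma$. We have $|L|\le C\be$ and
\[
\Pi_T=\Pi+L+L^*+LL^*-L^*L+O(\be^3),\qquad\langle\vec T,\vec M\rangle=1-\tfrac12|L|^2+O(\be^3).
\]
These follow by Taylor expansion for small $\be$, and are trivial otherwise. Testing with $|\bn|^2W$ and $\chi\bn$, and using \eqref{Dp}, gives \eqref{v1} and \eqref{v2}.

For \eqref{v3} test with $\zeta=(I-A)W$. For a normal vector $v$ we have $D_v\zeta=-A_vW$. For a tangent vector $v$, with $\tilde v=(I-A)^{-1}v$,
\[
D_v\zeta=(I-A)\nabla_{\tilde v}W-(\nabla_{\tilde v}A)_{\bn}W+\mathrm{II}(\tilde v,(I-A)W).
\]
The two off-diagonal blocks of $D\zeta$ cancel against $L+L^*$, up to $O(|W||\bn||L|)$. By the Codazzi equation, the tangential block has trace $\dv W-\bn\cdot\nabla_W\vec H+O(|W||\bn|^2)$. So, up to the integrand on the right of \eqref{v3},
\[
\dv_T\zeta=\dv W-\langle\nabla W,L^*L\rangle .
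\]
As in \cite{KW1}, we remove the leading term by using the projection of $T$. Since $W$ is tangent to $\Gamma$,
\[
0=\partial T\big(\bp^*(W\lrcorner\,\mathrm{vol}_M)\big)=\int\frac{\langle\vec T,\vec M\rangle}{\det(I-A)}\,\dv W .
\]
The fraction equals $1-\frac12|L|^2+O(|\bn|^2+\br)$. Subtracting the two identities gives \eqref{v3}.
\end{proof}

\subsection{The frequency function and a growth estimate}
Suppose now that $0\in\Gamma$, that $\Gamma$ is tangent to $\partial P_0^+$ at $0$ and is $C^4$ close to it, and that $Du(0)=0$. Let $\pi_\Gamma$ be the nearest point projection onto $\Gamma$. Define $d\ge0$ on $M$ by
\[
d(X)^2=|\pi_\Gamma X|^2+|X-\pi_\Gamma X|^2 .
\]
Then $d^2=|X|^2+O(|X|^3)$ is smooth, and $\nabla d$ is tangent to $\Gamma$. If $g$ is the metric of $M$, then $\frac12\nabla^2d^2=g+O(d)$. Consequently $|\nabla d|=1+O(d)$ and $d\,\Delta d=n-1+O(d)$, and the field $Y=d\,\nabla d/|\nabla d|^2$ satisfies $\nabla Y=I+O(d)$.

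\begin{definition}
Let $\phi(t)=(1-t^2)_+^4$. The \emph{frequency of $T$ relative to $M$} is $N(r)=rD(r)/H(r)$, where
\[
D(r)=\int\phi(d/r)|L|^2,\qquad H(r)=-\int\phi'(d/r)\frac{|\nabla d|^2}d|\bn|^2 .
\]
\end{definition}

Put also
\[
I(r)=-\frac1r\int\phi'(d/r)\,\bn\cdot L\nabla d,\qquad R(r)=-\frac1{r^2}\int\phi'(d/r)\,d\,\frac{|L\nabla d|^2}{|\nabla d|^2},
\]
so that $I^2\le HR$. Apply \eqref{v1}, \eqref{v2} and \eqref{v3} to $\phi'(d/r)\nabla d$, $\phi(d/r)$ and $\phi(d/r)Y$ respectively. With $\mathcal E(r)=Cr^{-1}\int_{\{d<r\}}\br$, we find
\begin{equation}\label{ode}
\begin{gathered}
|rH'-(n-1)H-2rI|\le CrH+\mathcal E,\qquad|D-I|\le CrH+\mathcal E,\\
|rD'-(n-2)D-2rR|\le Cr(D+H)+\mathcal E .
\end{gathered}
\end{equation}
Without $\mathcal E$ these give $N'\ge-C(N+r)$. We need the resulting growth estimate, with a constant close to $1$, when the frequency is large. Let $P=n+10$. For $c>0$ and $k\in\mathbb N$ set
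\[
\rho_k=\frac ck,\qquad\varepsilon_k(r)=\Big(\frac{4r}{5\rho_k}\Big)^k,\qquad\langle f\rangle_r^2=r^{-n}\int\Big(1-\frac{|z|^2}{r^2}\Big)_+^3|f|^2\dT .
\]

\begin{theorem}\label{growth}
Let $c$ be small depending on $n,m,Q$, and let $k$ be large depending also on $c$. Let $u$ be a reference graph on $\{|z|<(1+\frac1{2k})\rho_k\}$ with $Du(0)=0$. Suppose that over this set:
\begin{itemize}
\item[(i)] $\bmm\le\varepsilon_k(|z|)^{3/2}$;
\item[(ii)] on $\spt T$ we have $|y-u|\le|z|^{-P}\varepsilon_k(|z|)$, and $|y-u|=O(|z|^k)$ as $z\to0$;
\item[(iii)] $\langle y-u\rangle_{\rho_k}\le(4/5)^k$.
\end{itemize}
Then, with $C$ independent of $c$ and $k$,
\begin{gather}
\langle y-u\rangle_r\le(1+Cc)\,\varepsilon_k(r)\quad\text{for }0<r\le\rho_k,\label{growth1}\\
|y-u|\le k^{n+3}\varepsilon_k(|z|)\quad\text{on }\spt T\cap\{|z|\le(1-\tfrac1{4k})\rho_k\}.\label{growth2}
\end{gather}
\end{theorem}

\begin{proof}
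On $\spt T$, both $d/|z|$ and $|\bn|/|y-u|$ equal $1+O(|z|)$. Hence
\begin{equation}\label{sandwich}
(1-Cr)\langle y-u\rangle^2_{r(1-Cr)}\le\tfrac18r^{1-n}H(r)\le(1+Cr)\langle y-u\rangle^2_{r(1+Cr)} .
\end{equation}
For $r\le\rho_k$, these changes of radius alter $r^k$ by a factor $1+O(c)$. Let $\rho=\rho_k(1-C\rho_k)$ and $a=(4/(5\rho_k))^{2k}$, so that $\varepsilon_k(r)^2=ar^{2k}$.

Apply \eqref{higher} on balls of radius $r/(100k)$, and note that $k\le1/r$. By (i) and (ii), $\mathcal E(r)\le r^{-C}\varepsilon_k(r)^{2+\gamma}$. For any fixed $j$, $\sup_{r\le\rho_k}r^{-j}\varepsilon_k(r)^\gamma\to0$ as $k\to\infty$. So for large $k$ we have $\mathcal E(r)\le ar^{n+2k}$ on $(0,\rho]$.

Let $G=r^{1-n-2k}H$ and $\mathcal W=r^{1-n-2k}(rD-kH)$. By (ii), $G^*=\sup_{(0,\rho]}G$ is finite. From \eqref{ode},
\begin{gather*}
|rG'-2\mathcal W|\le Cr(G^*+a),\\
r\mathcal W'\ge2r^{1-n-2k}(r^2R-2krI+k^2H)-C_1r\mathcal W-Ckr(G^*+a).
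\end{gather*}
The first term on the right of the second line is nonnegative, since $I^2\le HR$. As $G$ is bounded, the first line forces $\limsup_{r\to0}\mathcal W\ge0$. Integrating the inequality for $(e^{C_1r}\mathcal W)'$ gives $\mathcal W\ge-Ckr(G^*+a)$. Therefore $G'\ge-Ck(G^*+a)$, and
\[
G^*\le G(\rho)+Cc\,(G^*+a).
\]
By (iii) and \eqref{sandwich}, $G(\rho)\le8(1+Cc)a$. So $G^*\le8(1+Cc)a$, which gives \eqref{growth1} for $r\le\rho_k(1-C\rho_k)$. For the remaining radii use (iii) and the monotonicity of $r^n\langle y-u\rangle_r^2$.

Finally apply \eqref{meanvalue} with $\ell=|z|/(100k)$, and \eqref{growth1} with $r=(1+\frac1{4k})|z|$. On the relevant cylinder the weight in $\langle\cdot\rangle_r$ is at least $k^{-3}/C$. This gives \eqref{growth2}.
\end{proof}

\section{Points of infinite order: exponential decay}\label{sec:exp}

Throughout this section and the next, $0\in\Gamma$ has infinite order and $\Theta(0)>1/2$.

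\subsection{The formal expansion}

\begin{lemma}\label{formal}
After an orthogonal transformation, $T$ has the unique tangent cone $\bK_Q$ at $0$, with $Q\ge2$. There is a formal power series $\hat u(x)$, with no constant or linear term, which formally solves $\cM\hat u=0$ and whose graph formally contains $\Gamma$. For every $j$, its truncation to degree $j$ differs from $y$ by $O(|x|^{j+1})$ on $\spt T$ near $0$.
\end{lemma}

\begin{proof}
Let $r_i=2^{-i}$. Choose models $M_i$ at $(0,r_i)$ whose distance from $\spt T\cap\bB_{r_i}$ is $O(r_i^\infty)$, meaning $O(r_i^j)$ for every $j$. Every subsequential limit of $r_i^{-1}M_i$ is an analytic graph containing the part of a tangent cone in $\bB_1$. So that cone lies in a plane and is flat. As $\Theta(0)>1/2$, its support is the whole plane, and the limit graph is a piece of this plane.

Thus for large $i$, in coordinates depending on $i$, (H) holds at scale $r_i$ and both $M_i$ and $M_{i+1}$ are graphs of small slope. Since every fibre meets $\spt T$, these graphs differ by $O(r_i^\infty)$ on $B_{r_i/4}$. By (M2) the same is true of each derivative on $B_{r_i/8}$. Hence the planes $T_0M_i$ converge. Take the limit as $P_0$, and write $M_i$ as the graph of $u_i$ over it. Summing over $i$, we see that each derivative of $u_i$ is bounded on $B_{r_i/16}$ uniformly in $i$, and converges at $0$ with error $O(r_i^\infty)$. The limits define $\hat u$, and Taylor's theorem gives the last assertion. All tangent cones lie in $P_0$, and their multiplicities are those of the projection of $T$ near $0$.
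\end{proof}

\subsection{Solving the Laplace equation in polynomials}
For a homogeneous polynomial $f$ let $\|f\|=\|f\|_{L^2(S^{n-1})}$. If $f$ has degree $j\ge1$, expansion in spherical harmonics gives
\begin{equation}\label{bernstein}
\|Df\|\le Cj\|f\|,\qquad\sup_{S^{n-1}}|f|\le Cj^{n/2}\|f\| .
\end{equation}

\begin{lemma}\label{poly}
There is a linear map $\cG$, taking homogeneous polynomials of degree $j-2$ to homogeneous polynomials of degree $j$, such that
\[
\Delta\cG g=g,\qquad\cG g=0\ \text{ on }\{z_n=0\},\qquad\|\cG g\|\le Cj^{-1}\|g\| .
\]
\end{lemma}

\begin{proof}
Let $Y(z')$ be a harmonic homogeneous polynomial of degree $l$ on $\R^{n-1}$, normalized in $L^2(S^{n-2})$. Put $\lambda=l+(n-2)/2$, and let $p_i$ be the orthonormal polynomials for the weight $(1-t^2)^{\lambda-1/2}$ on $(-1,1)$. On $S^{n-1}$, the function $p_i(z_n)Y(z')$ is a normalized spherical harmonic of degree $i+l$. As $i$ and $Y$ vary, these functions give an orthonormal basis. So we may fix $Y$, put $N=j-l$, and assume that $g=\sum_{s\ge1}g_sp_{N-2s}Y$ on the sphere.

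Let $\mu_s=2s(2j-2s+n-2)\ge2sj$. For any $v_0$, the function
\[
v=\Big(v_0p_N+\sum_{s\ge1}\mu_s^{-1}g_sp_{N-2s}\Big)Y
\]
extends to a homogeneous polynomial of degree $j$ with $\Delta v=g$. If $N$ is odd, take $v_0=0$. If $N$ is even, take $v_0=-\sum_s\mu_s^{-1}g_sp_{N-2s}(0)/p_N(0)$. In both cases $v=0$ on $\{z_n=0\}$, and it remains to bound $v_0$.

The Gegenbauer recurrence is $tp_i=b_{i+1}p_{i+1}+b_ip_{i-1}$, with
\[
b_i^2=\frac{i(i+2\lambda-1)}{4(i+\lambda)(i+\lambda-1)} .
\]
For odd $i$ it gives
\[
\frac{p_{i-1}(0)^2}{p_{i+1}(0)^2}=\frac{i+1}i\cdot\frac{(i+2\lambda)(i+\lambda-1)}{(i+2\lambda-1)(i+\lambda+1)}\le\frac{i+1}i .
\]
Hence $p_{N-2s}(0)^2/p_N(0)^2\le\prod_{i=1}^s\frac{2i}{2i-1}\le2\sqrt s$. By the Cauchy--Schwarz inequality, $|v_0|^2\le j^{-2}\|g\|^2\sum_ss^{-3/2}$.
\end{proof}

\subsection{The iteration}

\begin{proposition}\label{exponential}
After a dilation there is $c_0\in(0,1)$ with the following property. For every small $r$ there is a smooth function $u^r$ on $B_{2r}$ such that
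\[
Du^r(0)=0,\qquad\sum_{i=2}^4|D^iu^r|\le\frac12,\qquad\sup_{\spt T\cap\bC_{2r}}|y-u^r|+\sup_{B_{2r}}|\cM u^r|\le e^{-c_0/r}.
\]
\end{proposition}

\begin{proof}
We choose first $c$ small and then $k_0$ large. By the Cauchy--Kovalevskaya theorem there is an analytic minimal graph $u_*$, containing $\Gamma$ near $0$, that agrees with $\hat u$ through degree $k_0$. Dilate $T$ and restrict it to a ball, so that (H) holds, $|y-u_*|\le|z|^{k_0}$ on $\spt T$, and $\psi$ and $u_*$ are as small as we wish on a complex ball of radius $2$. The constants $C$ below are then independent of $c$ and $k_0$.

\emph{Step 1: formal solutions.} For the graph of $u_*+v(z)$, the minimal surface system in nondivergence form reads
\[
\Delta v=\cN(v):=B(z,Dv)D^2v+b(z,Dv).
\]
Here $B$ and $b$ are holomorphic and bounded on a fixed neighborhood of the origin, $B(0,0)=0$ and $b(z,0)=0$. We consider series with no constant or linear term. For these, the term of degree $j-2$ in $\cN(v)$ depends only on the terms of $v$ of degree less than $j$. So for each series $a$, the equation $v=a+\cG\cN(v)$ has a unique formal solution $v[a]$.

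The series $\hat v=\hat u-u_*$, written in the variable $z$, equals $v[\sum_{j\ge k_0}a_j]$ for certain homogeneous $a_j$ of degree $j$. Each $a_j$ is harmonic and vanishes on $\{z_n=0\}$, and so is odd in $z_n$. Let $\mathsf T_K$ denote truncation to degree at most $K$, and define
\[
v^k=v\Big[\sum_{j<k}a_j\Big],\qquad U_k=\mathsf T_{2k}v^k,\qquad u_k=u_*+U_k(z).
\]
The graph of $u_k$ contains $\Gamma$, and $U_{k_0}=0$. By Lemma~\ref{formal},
\begin{equation}\label{leading}
y-u_k=a_k(z)+O(|z|^{k+1})\quad\text{on }\spt T .
\end{equation}

For a series $f=\sum f_j$ put $\|f\|_\rho=\sum\rho^j\|f_j\|$ and $|f|_\rho=\sum\rho^j\sup_{S^{n-1}}|f_j|$. Then $|fg|_\rho\le|f|_\rho|g|_\rho$ and $\|fg\|_\rho\le|f|_\rho\|g\|_\rho$. Let $K\rho\le3c$. If $V$ is a polynomial of degree at most $K$ with $\|V\|_\rho\le2\rho^P$, then \eqref{bernstein} gives
\begin{equation}\label{C4}
|D^iV|_\rho\le\rho\qquad(0\le i\le4).
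\end{equation}
For two such polynomials,
\[
\cN(V)-\cN(V')=\tilde B\,D^2(V-V')+\tilde b\,D(V-V'),\qquad|\tilde B|_\rho\le C\rho,\quad|\tilde b|_\rho\le C .
\]
By Lemma~\ref{poly} and \eqref{bernstein}, $\mathsf T_K\cG\cN$ has Lipschitz constant at most $CK\rho\le Cc$ on this set, in the norm $\|\cdot\|_\rho$. It maps $0$ to $0$. By the contraction principle, if $a,a'$ have degree at most $K$ and $\|a\|_\rho,\|a'\|_\rho\le\rho^P$, then
\begin{equation}\label{contraction}
\|\mathsf T_Kv[a]\|_\rho\le2\rho^P,\qquad\|\mathsf T_K(v[a]-v[a'])-(a-a')\|_\rho\le Cc\,\|a-a'\|_\rho .
\end{equation}

\emph{Step 2: the induction hypothesis.} We claim that for every $k\ge k_0$, the function $u_k$ satisfies (ii) and (iii) of Theorem~\ref{growth}, and
\begin{equation}\label{coeff}
\|a_j\|\rho_j^j\le j^3(4/5)^j\qquad\text{for }k_0\le j<k .
\end{equation}
This is clear for $k=k_0$. Assume it for $k$, and let $\rho\in[\rho_k,\frac65\rho_k]$. By \eqref{coeff},
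\begin{equation}\label{sum}
\sum_{k_0\le j<k}\|a_j\|\rho^j\le\sum_{k_0\le j<k}j^3\Big(\frac{24}{25}\Big)^j\Big(\frac jk\Big)^j\le k^{-P}\sum_{j\ge k_0}j^{P+3}\Big(\frac{24}{25}\Big)^j\le\rho^P
\end{equation}
if $k_0$ is large. So \eqref{contraction} and \eqref{C4} apply with $K=2k+2$, and $u_k$ is a reference graph on $\{|z|<\frac65\rho_k\}$. The series $\Delta U_k-\cN(U_k)$ has no terms of degree below $2k-1$. It and its gradient are bounded by $C$ in the norm $|\cdot|_{6\rho_k/5}$. Hence
\[
\bmm\le C\Big(\frac{5|z|}{6\rho_k}\Big)^{2k-2}.
\]
Since $(5/6)^2<(4/5)^{3/2}$, hypothesis (i) holds. So Theorem~\ref{growth} applies to $u_k$.

\emph{Step 3: the next coefficient.} Let
\[
m_k^2=(Q-\tfrac12)\int_0^1(1-t^2)^3t^{2k+n-1}\,dt\ge k^{-4}/C .
\]
Because $|a_k|^2$ is even in $z_n$, \eqref{leading} and \eqref{growth1} give
\begin{equation}\label{next}
m_k\|a_k\|\,r^k=r^k\lim_{t\to0}t^{-k}\langle y-u_k\rangle_t\le(1+Cc)\,\varepsilon_k(r)\qquad(r>0).
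\end{equation}
This proves \eqref{coeff} for $j=k$, so \eqref{sum} holds with this term included. Write
\[
U_{k+1}-U_k=\mathsf T_{2k+2}(v^{k+1}-v^k)+(\mathsf T_{2k+2}-\mathsf T_{2k})v^k .
\]
Apply \eqref{contraction} at radius $\rho_k$ to the first term, and at radius $\frac65\rho_k$ to the second. We get $U_{k+1}-U_k=a_k+w$, where $w$ has no terms of degree below $k$ and
\begin{equation}\label{tail}
\|w\|_{\rho_k}\le Cc\,\|a_k\|\rho_k^k+(5/6)^{2k}.
\end{equation}
In particular $|U_{k+1}-U_k|\le k^{n+3}\varepsilon_k(|z|)$ for $|z|\le\rho_k$. By \eqref{growth2}, on $\spt T\cap\{|z|\le(1-\frac1{4k})\rho_k\}$,
\[
|y-u_{k+1}|\le2k^{n+3}\varepsilon_k(|z|)\le|z|^{-P}\varepsilon_{k+1}(|z|).
\]
Since $(1+\frac1{2k+2})\rho_{k+1}\le(1-\frac1{4k})\rho_k$, this and \eqref{leading} give (ii) for $k+1$.

\emph{Step 4: the gain.} Let $r=\rho_{k+1}$, and let $\be$ refer to $u_k$. Over $\{|z|<r\}$ we have $|\vec T-\vec e\,|\le\be+Cr$. So for a function $F(z)\ge0$ supported there,
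\[
\int F\dT\le(1+Cr)\int\bq F\,dz+C\sup F\int_{\{|z|<r\}}\be^2\dT .
\]
The last integral is at most $r^{-C}(4/5)^{2k}$ by Proposition~\ref{local}. Together with \eqref{tail} and \eqref{next}, this gives
\[
\langle U_{k+1}-U_k\rangle_r\le(1+Cc)\,m_k\|a_k\|r^k+o\big((4/5)^k\big)\le(1+Cc)\,\varepsilon_k(r)+o\big((4/5)^k\big).
\]
By \eqref{growth1} and the triangle inequality,
\[
\langle y-u_{k+1}\rangle_r\le\Big(2(1+Cc)\Big(\frac k{k+1}\Big)^k+o(1)\Big)\Big(\frac45\Big)^k .
\]
Since $2/e<4/5$, this is (iii) for $k+1$, provided $c$ is small and $k_0$ is large. The induction is complete.

For $\rho_{k+1}<4r\le\rho_k$ take $u^r=u_k$. The proposition follows from \eqref{C4}, (i) and \eqref{growth2}.
\end{proof}

\section{Exponential decay forces the sheets to coincide}\label{sec:watson}

We keep the setting of Proposition~\ref{exponential}. Put
\[
\Lambda(x)=x_n/|x|^2,\qquad\Omega_s=\{\Lambda>s\}.
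\]
The set $\Omega_s$ is a ball of diameter $1/s$ with $0$ on its boundary. For large $s$ it lies in $\{x_n>\psi(x')\}$. In this section constants may also depend on $c_0$.

\begin{proposition}\label{single}
For large $s$, $\spt T\cap\pi^{-1}(\Omega_s)$ is the graph of a single $C^2$ function. The same holds over the reflected ball $-\Omega_s$.
\end{proposition}

The two sides are treated in the same way, so we discuss only $\Omega_s$.

\subsection{Fitting a minimal graph to the average}
Fix $\delta'$ much smaller than $\delta$. For a ball $B$ on one side of $\pi(\Gamma)$ let
\[
\bs(B)=\min\Big\{\sup_{\spt T\cap\pi^{-1}B}|y-w(x)|\ :\ \cM w=0\text{ and }|Dw|\le\delta'\text{ on }B\Big\}.
\]
This quantity is monotone under inclusion. Define the average $\bar u\in L^1$ by $\int\zeta\,\bq\,\bar u\,dx=T(\zeta(x)\,y\,dx)$.

\begin{lemma}\label{fit}
Let $B$ have radius $\ell$, and suppose that $h=\bs(8B)$ is sufficiently small compared with $\ell$. Then there is $w$ on $3B$ with $\cM w=0$, $|Dw|\le2\delta'$, and
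\[
\sup_{\spt T\cap\pi^{-1}(3B)}|y-w|\le Ch,\qquad\ell^{-n}\int_{3B}|\bar u-w|\le Ch^2/\ell .
\]
\end{lemma}

\begin{proof}
Take $\ell=1$ and let $w_0$ attain $\bs(8B)$. By (M2) and Proposition~\ref{local}, the tilt relative to $w_0$ satisfies $\int_{\pi^{-1}(4B)}\be^2\dT\le Ch^2$. For a positively oriented plane of slope $p$, the $(y,x)$ block of the orthogonal projection is $DJ(p)/J(p)$. So the $(y_a,x_i)$ entry of $\Pi_T$ equals
\[
\partial_{p^a_i}J(Dw_0)\langle dx,\vec T\rangle+\sum_{b,j}\partial^2_{p^a_ip^b_j}J(Dw_0)\,\big\langle d(y-w_0)_b\wedge(e_j\lrcorner\,dx),\vec T\big\rangle+O(\be^2).
\]
Test the first variation with $(0,\zeta(x))$, where $\zeta\in C_c^\infty(4B)$. The first term contributes nothing, since $\cM w_0=0$. Stokes' theorem applied to the second gives
\[
\Big|\int(\bar u-w_0)\cdot\mathcal L\zeta\,dx\Big|\le Ch^2\sup|D\zeta|,\qquad\mathcal L\zeta=\dv\big(D^2J(Dw_0)D\zeta\big).
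\]
The Dirichlet problem for $\mathcal L$ on $4B$ is uniquely solvable, with $\sup|D\zeta|\le C\|\mathcal L\zeta\|_{L^{2n}}$. By duality there is $v$ with $\mathcal Lv=0$ and $\|\bar u-w_0-v\|_{L^1(4B)}\le Ch^2$. Interior estimates give $\|v\|_{C^3(3B)}\le Ch$, so $|\cM(w_0+v)|\le Ch^2$ on $3B$. Now apply (M1).
\end{proof}

\subsection{A weighted inequality}
Let $\theta\in[0,\pi/2)$ be the angle between $x$ and $e_n$. For large $\tau$ set
\begin{gather*}
\ell(x)=\frac{|x|^2}\tau,\qquad\beta=1-\frac{c_0}{4\tau},\qquad\varphi(x)=|x|^{-\beta}\cos\beta\theta,\\
\Psi(t)=t-\sqrt t,\qquad\Phi=\tau\Psi(\varphi).
\end{gather*}
On $\Omega_s$, for $s\ge2$,
\begin{equation}\label{weight}
\max\{1,\Lambda|x|^{1-\beta}\}\le\varphi\le\Lambda+\frac{c_0}{2\tau|x|}.
\end{equation}
Indeed, $\cos\theta\le\cos\beta\theta\le\cos\theta+2(1-\beta)$. This also gives $\varphi\ge1$ when $|x|\ge\tau^{-4}$. For smaller $|x|$ use $\cos\beta\theta\ge1-\beta$. Note that $\frac12\le\Psi'\le1$ on $[1,\infty)$.

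\begin{lemma}\label{carleman}
Let $s$ and $\tau$ be large. Let $u$ be a reference graph on $\Omega_s$ with $|Du|\le2|x|$, and suppose that $|y-u|\le\delta\ell$ on $\spt T$ over $\Omega_s$. Then for $0\le\zeta\in C_c^1(\Omega_s)$,
\[
\int\zeta e^{2\Phi}|\bn|^2\dT\le C\int e^{2\Phi}\ell^{-4}\Big((\zeta+|\nabla\zeta|)\,\br+|\nabla\zeta|\,(|\bn|^2+|L|^2)\Big)\dT .
\]
Here functions of $x$ are regarded as functions on $M$.
\end{lemma}

\begin{proof}
We first check pseudoconvexity in the Euclidean metric. Let $\nu=D\varphi/|D\varphi|$. In each meridian half-plane, $\varphi=\operatorname{Re}(x_n+i|x'|)^{-\beta}$ is harmonic, $|D\varphi|=\beta|x|^{-\beta-1}$, and
\[
D^2\varphi(\nu,\nu)=\beta(\beta+1)|x|^{-\beta-2}\cos\beta\theta .
\]
The directions orthogonal to the meridian plane are eigenvectors of $D^2\varphi$, with eigenvalue $-\beta|x|^{-\beta-2}\sin((\beta+1)\theta)/\sin\theta$. Since $\beta\tan\theta\ge\tan\beta\theta$, it follows that
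\[
D^2\varphi(e,e)+D^2\varphi(\nu,\nu)\ge0\qquad\text{for all unit }e\perp\nu .
\]

From now on use the metric $g$ of $M$. It differs from the Euclidean one by $O(|x|^2)$, and its Christoffel symbols are $O(|x|)$. So the last inequality holds up to an error $C|x|^{-\beta}$. Put
\[
\xi=\nabla\Phi,\qquad\nu=\xi/|\xi|,\qquad\lambda=|x|\cos\beta\theta,\qquad\kappa=\tau\Psi''(\varphi)|\nabla\varphi|^2 .
\]
Then $|\xi|$ is comparable to $\tau\varphi/\lambda$, and $\kappa$ is comparable to $\tau\varphi^{1/2}\lambda^{-2}$. Also $|\nabla^j\Phi|\le C|\xi|\lambda^{1-j}\le C\ell^{-j}$ for $1\le j\le3$. Define
\[
\mu=\nabla^2\Phi(\nu,\nu)-\kappa/2,\qquad\mathsf A=\nabla^2\Phi+\mu g .
\]
For unit $e\perp\nu$ we have $\mathsf A(e,e)\ge\kappa/2-C\tau|x|^{-\beta}\ge\kappa/4$. Moreover $|\mathsf A|\le C|\xi|/\lambda$. By Young's inequality, for large $\tau$,
\begin{equation}\label{positive}
2\xi\otimes\xi+\mathsf A\ge\frac\kappa8\,g .
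\end{equation}

Let $b=|\xi|^2+\frac12\Delta\Phi+\mu$, $V_0=(\Delta\Phi-2|\xi|^2)\xi$ and $V_1=\nabla(\frac12\Delta\Phi+\mu)$. Add the integrands on the left of \eqref{v3} for $W=\zeta e^{2\Phi}\xi$, of \eqref{v2} for $\chi=\zeta e^{2\Phi}b$, and of \eqref{v1} for $W=-\frac12\zeta e^{2\Phi}V_0$. Apart from terms containing $\nabla\zeta$, the first two add up to $\zeta e^{2\Phi}$ times
\[
2|L\xi|^2+\langle\mathsf A,L^*L\rangle+\bn\cdot L(2b\xi+\nabla b).
\]
The third is $\zeta e^{2\Phi}$ times
\[
-\bn\cdot LV_0+\big(2|\xi|^4+2\nabla^2\Phi(\xi,\xi)-\tfrac12\dv(\Delta\Phi\,\xi)\big)|\bn|^2 .
\]
With $K=L+\bn\otimes d\Phi$, the sum of these two expressions is
\[
2|K\xi|^2+\langle\mathsf A,K^*K\rangle+\frac\kappa2|\xi|^2|\bn|^2+\bn\cdot LV_1-\frac12\dv(\Delta\Phi\,\xi)|\bn|^2 .
\]
By \eqref{positive}, the first three terms are at least $\frac\kappa8(|K|^2+|\xi|^2|\bn|^2)$. The last two are bounded by $C\lambda^{-2}(|K|^2+|\xi|^2|\bn|^2)$. After division by $\zeta e^{2\Phi}$, the same bound holds for those errors in Lemma~\ref{variations} that involve neither $\br$ nor $\nabla\zeta$. Since $\kappa\ge\tau\lambda^{-2}/C$, all these terms are absorbed. What remains is bounded by the right-hand side of the lemma.
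\end{proof}

\subsection{Proof of Proposition~\ref{single}}
Write $\bs_\tau(x)=\bs(B_{20\ell(x)}(x))$. By Proposition~\ref{exponential} and (M1), for all large $s$ and $\tau$,
\begin{equation}\label{decay}
\bs_\tau(x)\le Ce^{-c_0/|x|}\quad\text{on }\Omega_s .
\end{equation}
On a ball of radius $C\ell$, the oscillation of $\Phi$ is $O(1)$, that of $\Lambda$ is $O(1/\tau)$, and $\ell$ changes by a factor close to $1$.

Fix $p=(2n+10)/\gamma$ and a large $\tau_0$. Define
\[
\tau_i=2^i\tau_0,\qquad s_0=\tau_0^{1/4},\qquad s_{i+1}=s_i+6\tau_i^{-1/2},
\]
so that $s_i\le s_0+1$ for all $i$. We prove by induction on $i$ that
\begin{equation}\label{induct}
\bs_{\tau_i}(x)\le(|x|^2/\tau_i)^p\quad\text{on }\Omega_{s_i}.
\end{equation}
By \eqref{decay} this holds wherever $|x|\le\tau_i^{-1/4}$. In particular it holds for $i=0$. Assume it up to index $i$, and write $\tau=\tau_i$, $s=s_i$, $\sigma=\tau^{-1/2}$ and $\bs=\bs_\tau$.

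\emph{Step 1: a reference graph.} Cover $\Omega_{s+\sigma}$ by balls $B^j=B_{\ell(x_j)}(x_j)$ with centers in this set and bounded overlap. Take a subordinate partition of unity $\chi_j$ with $|D^l\chi_j|\le C\ell^{-l}$. Let $w_j$ be given by Lemma~\ref{fit}, and put $u=\sum\chi_jw_j$.

If $x\in B^j\cap B^{j'}$, then on $B_{\ell(x)}(x)$ both $w_j$ and $w_{j'}$ differ from $\bar u$ by at most $C\bs(x)^2/\ell$ in the mean. By (M2), $|D^l(u-w_j)|\le C\ell^{-l-1}\bs^2$ on $B^j$ for $l\le3$. Hence
\begin{equation}\label{center}
|y-u|\le C\bs\ \text{ on }\spt T,\qquad\bmm\le C\ell^{-4}\bs^2 .
\end{equation}

To bound the derivatives of $u$ at $x$, consider the graphs attaining $\bs_{\tau_0}(x),\dots,\bs_{\tau_i}(x)$, followed by $w_j$. By \eqref{induct} and (M2), the derivatives at $x$ of order at most $3$ of consecutive members differ by at most $C(|x|^2/\tau_l)^{p-3}$, for $l=0,\dots,i$. With $\ell_0=|x|^2/\tau_0$, the first member differs from $u^{|x|}$ on $B_{\ell_0}(x)$ by $C\ell_0^p$ in $C^0$ and by $C\ell_0^{-3}$ in $C^4$. By interpolation it differs by at most $\ell_0$ in $C^3$. Summing, we see that $u$ is a reference graph on $\Omega_{s+\sigma}$ with $|Du|\le2|x|$.

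By (M1) and \eqref{meanvalue}, for $x\in\Omega_{s+2\sigma}$,
\begin{equation}\label{converse}
\bs(x)^2\le C\ell^{-n}\int_{\bC_{40\ell}(x)}|\bn|^2\dT+C\ell^4\sup_{B_{40\ell}(x)}\bmm^2 .
\end{equation}

\emph{Step 2: a weighted maximum principle.} Let
\[
S=\sup_{\Omega_s}\ell^ne^\Phi\bs,\qquad S_0=\sup_{\Omega_s\setminus\Omega_{s+4\sigma}}\ell^{-4}e^\Phi\bs .
\]
Both are finite by \eqref{decay}, because $\beta<1$. Apply Lemma~\ref{carleman} with $\zeta$ a function of $\Lambda$ that vanishes for $\Lambda\le s+2\sigma$ and equals $1$ for $\Lambda\ge s+3\sigma$. We may assume $|\nabla\zeta|\le C/\ell$. An additional cutoff near the origin can be removed in the limit, by \eqref{decay} and \eqref{higher}.

Estimate the right-hand side using \eqref{center} and \eqref{higher} on balls of radius $\ell$. This gives
\[
\int\zeta e^{2\Phi}|\bn|^2\dT\le CS_0^2+C\sup_{\Omega_s}\ell^{-9}e^{2\Phi}\bs^{2+\gamma}\le CS_0^2+C\tau^{-1}S^2,
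\]
where we used $\bs^\gamma\le\ell^{2n+10}$. By \eqref{converse} and \eqref{center}, the same expression bounds $\ell^{2n}e^{2\Phi}\bs^2$ on $\Omega_{s+4\sigma}$. So $S\le CS_0$.

\emph{Step 3: conclusion.} By \eqref{weight}, $\Phi\le\tau\Psi(s+4\sigma)+c_0/(2|x|)$ where $\Lambda\le s+4\sigma$. So \eqref{decay} gives
\[
S_0\le C\tau^4e^{\tau\Psi(s+4\sigma)}.
\]
This is where the rate $e^{-c_0/|x|}$ is needed. Now let $x\in\Omega_{s+6\sigma}$ with $|x|\ge(2\tau)^{-1/4}$. By \eqref{weight},
\[
\varphi(x)\ge(s+6\sigma)(1-\tau^{-1}\log\tau)\ge s+5\sigma .
\]
Therefore $\bs_{2\tau}(x)\le\bs(x)\le C\tau^{2n+4}e^{-\sqrt\tau/2}$. This proves \eqref{induct} for $i+1$ if $\tau_0$ is large.

Letting $i\to\infty$, we see that each fibre over $\Omega_{s_0+2}$ meets $\spt T$ in exactly one point. The functions $u$ of Step~1 converge to the corresponding function and are bounded in $C^3$. \qed

\subsection{Proof of Theorem~\ref{ucp}}
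By (B3) we may assume $\Theta(0)>1/2$, so that Proposition~\ref{single} applies. Work in a cylinder where (H) holds. Let $\Sigma^+$ and $\Sigma^-$ be the components of the interior regular set of $T$ that contain the two graphs. The multiplicity of $T$ is $Q$ on $\Sigma^+$ and $Q-1$ on $\Sigma^-$, so these components are distinct.

The interior singular set is $\mathcal H^{n-1}$-null by \cite{Alm}. Hence $\partial\cur{\Sigma^\pm}$ is an integer multiple of $\cur\Gamma$ (\cite[4.1.20, 4.1.31]{Fed}). The projection of $\Sigma^+$ covers one of the two balls once and misses the other, and the reverse holds for $\Sigma^-$. So $\partial\cur{\Sigma^\pm}=\pm\cur\Gamma$. Write
\[
T=(Q-1)T_1+\cur{\Sigma^+}+T_2,\qquad T_1=\cur{\Sigma^+}+\cur{\Sigma^-}.
\]
The masses add, so all three summands are minimizing, and $T_1$ and $T_2$ have no boundary. At $0$, the current $T_1$ has density at least $1$, $\cur{\Sigma^+}$ has density at least $1/2$, and $T$ has density $Q-1/2$. So $T_1$ has density $1$ and $0\notin\spt T_2$. Near $0$, then, $\spt T=\spt T_1$, which is smooth by Allard's interior theorem (\cite[\S24]{Sim}). \qed

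\section{Points of finite order and proof of the main theorem}\label{sec:finite}

Fix $Q\ge2$, and let $\mathcal F=\{Z\in\Gamma:\Theta(Z)=Q-\frac12\}$.

\subsection{The linear problem}

\begin{lemma}\label{linear}
Let $f$ be a minimizer on $B_R$. Either all sheets of $f$ agree with one harmonic function that is odd in $x_n$, or the set
\[
\mathcal Z(f)=\{x:x_n=0,\ f(x)=Q\cur0\}
\]
has Hausdorff dimension at most $n-2$.
\end{lemma}

\begin{proof}
The sum $\sigma$ of the sheets is in $W^{1,2}(B_R)$ and is harmonic off $\{x_n=0\}$. So $w(x)=(\sigma(x)-\sigma(\bar x))/(2Q-1)$ is odd and harmonic on $B_R$. As in \cite{DZ}, subtract $w$ from every sheet. This changes the energy of all competitors by the same amount, and it does not change $\mathcal Z(f)$. So we may assume that $\sigma$ is even.

Radial inner and outer variations centered on $\{x_n=0\}$ preserve admissibility. So Almgren's frequency is monotone at such centers (\cite[Chapter~4]{DDHM}). If $f$ vanishes near one of them, it therefore vanishes identically. Otherwise, all tangent maps at points of $\mathcal Z(f)$ are nonzero minimizers, homogeneous of positive degree, with even $\sigma$. Convergence to them is locally uniform, by \eqref{holder}.

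Suppose that $\dim_{\mathcal H}\mathcal Z(f)>n-2$. Federer's dimension reduction, as in \cite[Chapter~3]{DS11}, then produces such a map that depends only on $x_n$. Any sheet on one side, joined to any sheet on the other, is a single-valued function that can be varied freely, and so is harmonic. Both sides carry sheets, since $Q\ge2$. Hence all sheets equal the same function $ax_n$. As $\sigma$ is even, $a=0$. This is a contradiction.
\end{proof}

\subsection{Scales with bounded doubling}
Fix $\theta=2^{-j_0}\le\theta_0/8$, with $\theta_0$ as in (M3).

\begin{lemma}\label{doubling}
Let $s>n-2$, $\epsilon>0$ and $A>1$, and let $\Gamma'\subset\Gamma$ be compact. There is $R$, depending on these data and on $T$, with the following property. If $Z\in\mathcal F\cap\Gamma'$ and
\begin{equation}\label{good}
r\le R^{-2},\qquad\Theta(Z,Rr)\le Q-\tfrac12+R^{-1},\qquad\bh(Z,\theta r)\ge A^{-1}\bh(Z,r)>0,
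\end{equation}
then $\mathcal H^s_\infty\big(\mathcal F\cap\overline{\bB_{\theta r}(Z)}\big)\le\epsilon r^s$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $Z_k,r_k$ with $R=k$. By (B1), a subsequence of $T_k=T_{Z_k,r_k}$ converges to a cone of density $Q-\frac12$. Let $\mathcal F_\infty\subset\overline{\bB_\theta}$ be the compact set of limit points of the rescaled sets. It suffices to show that $\dim_{\mathcal H}\mathcal F_\infty\le n-2$, passing to further subsequences as needed. If the cone is not flat, this follows from (B2), since $\mathcal F_\infty$ lies in its spine. So assume that the cone is $\bK_Q$.

By (M3), $h_k=\bh(Z_k,r_k)/r_k\to0$. Choose models $M_k$ for $T_k$ at $(0,1)$, at distance at most $2h_k$. They converge to a piece of $P_0$. So near the origin they are graphs over $P_0$ of functions $u_k$ that tend to $0$ on the complex unit ball. Let $f$ be the minimizer on $B_{1/4}$ given by Proposition~\ref{blowup}.

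\emph{The first alternative of Lemma~\ref{linear} does not hold.} Suppose that all sheets equal an odd harmonic function $w$. Then $w$ extends holomorphically to a neighborhood of the closed complex ball of radius $1/8$. For small complex $t$, let $u_k^t$ be the solution given by (M3) when $t\,\partial_nw(x',0)$ is added to the normal derivative of $u_k$. Then $u_k^t=u_k+t\dot u_k+O(t^2)$, uniformly in $k$. Also $\dot u_k\to w$, because any limit is harmonic and has the Cauchy data of $w$. The graph of $u_k^{h_k}$ is a model at $(0,\theta)$. Its $L^2$ distance from $T_k$ in $\bC_{2\theta}$ is $o(h_k)$. By \eqref{meanvalue}, this contradicts \eqref{good}.

\emph{We have $\mathcal F_\infty\subset\mathcal Z(f)\times\{0\}$.} Let $Y_k\in\overline{\bB_\theta}$ be boundary points of $T_k$ of density $Q-\frac12$, converging to $Y$. For $0<r\le1/2$ put
\[
\omega_k(r)=r^{-\alpha/2}\sup_{\spt T_k\cap\bB_r(Y_k)}\dist(\cdot,M_k),
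\]
with $\alpha$ as in \eqref{holder}. If $\sup\omega_k/h_k$ is bounded along a subsequence, then $|f(x)|=O(|x-Y|^{\alpha/2})$, and $Y\in\mathcal Z(f)$.

If not, choose $t_k$ with $\omega_k(t_k)\ge\frac12\sup\omega_k$. Then $t_k\to0$. Rescale $T_k$ and $M_k$ about $Y_k$ by $t_k$. Let $h_k'(R)$ be the largest distance from the rescaled support in $\bB_R$ to the rescaled $M_k$. Then $h_k'(1)\le1$, and for each $R$ and all large $k$,
\[
h_k'(R)\le2R^{\alpha/2}h_k'(1).
\]
The mass ratio of $T_k$ in $\bB_{1/2}(Y_k)$ tends to $Q-\frac12$. So the rescaled currents subconverge to a cone of this density. The height of this cone over $P_0$ grows sublinearly, so it lies in $P_0$. Up to a reflection it is $\bK_Q$, and $h_k'(1)\to0$.

Proposition~\ref{blowup} and a diagonal argument now give a minimizer $f'$ on $\R^n$ with $|f'(x)|\le C|x|^{\alpha/2}$. By \eqref{meanvalue}, $f'$ is not zero. But \eqref{holder}, applied on large balls, shows that $f'$ is constant, and hence zero. This contradiction proves the inclusion, and Lemma~\ref{linear} completes the proof.
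\end{proof}

\subsection{Proof of Theorem~\ref{finite}}
By (B2) and (B3), it suffices to treat the points of finite order in $\mathcal F$, for each $Q\ge2$. Identify a small compact piece $\Gamma'$ of $\Gamma$ with a cube in $\R^{n-1}$ by a bi-Lipschitz chart. Take it so small that its dyadic subcubes of generation $j$ have diameter at most $\theta2^{-j}$. For $\kappa\in\mathbb N$ let
\[
\mathcal S=\{Z\in\mathcal F\cap\Gamma':\bh(Z,2^{-J})\ge2^{-\kappa J}\text{ for infinitely many }J\}.
\]
Countably many such sets cover the points in question. Fix $s>n-2$ and $\epsilon>0$. We show that $\mathcal H^{s+\epsilon}(\mathcal S)<\infty$.

Choose $A$ with $j_0\kappa<\frac\epsilon2\log_2A$. Apply Lemma~\ref{doubling} with a small constant in place of its $\epsilon$. Call an index $j$ \emph{good} for $Z$ if \eqref{good} holds with $r=2^{-j}$, and \emph{bad} otherwise.

Let $Z\in\mathcal S$. The first two conditions in \eqref{good} hold for all large $j$. Let $J$ be as in the definition of $\mathcal S$. By monotonicity of $\bh$, the third condition fails for at most $j_0\kappa J/\log_2A+O(1)$ indices $j\le J$. Hence
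\begin{equation}\label{few}
\text{for infinitely many $J$, at most $\epsilon J$ indices $j\le J$ are bad for $Z$.}
\end{equation}

Call a cube of generation $j$ good if $j$ is good for some point of $\mathcal S$ in it, and bad otherwise. We build a weighted tree of cubes, whose root is $\Gamma'$ with weight $1$.
\begin{itemize}
\item In a good cube of generation $j$, Lemma~\ref{doubling} lets us cover $\mathcal S$ by disjoint proper dyadic subcubes, of generations $j_i$, with $\sum_i2^{-s(j_i-j)}\le1$. These are its children, and they receive the fractions $2^{-s(j_i-j)}$ of its weight.
\item The children of a bad cube are its $2^{n-1}$ dyadic children. Each receives the fraction $2^{1-n}\ge2^{-s-1}$ of its weight.
\end{itemize}
Any disjoint family of cubes in the tree has total weight at most $1$. A cube of generation $j$ with $b$ bad ancestors in the tree has weight at least $2^{-sj-b}$.

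Let $Z\in\mathcal S$, and let $J$ be as in \eqref{few}. The first cube in the tree that contains $Z$ and has generation $j\ge J$ satisfies $b\le\epsilon J\le\epsilon j$. So for each $J_0$, the set $\mathcal S$ is covered by the maximal cubes of the tree with $j\ge J_0$ and $b\le\epsilon j$. For these cubes $\sum2^{-(s+\epsilon)j}\le1$. Letting $J_0\to\infty$ gives $\mathcal H^{s+\epsilon}(\mathcal S)<\infty$. \qed

\subsection{Proof of Theorem~\ref{main}}
By Theorem~\ref{ucp}, every point of $\sing_bT$ has finite order. The conclusion follows from Theorem~\ref{finite}. \qed

\end{document}
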